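# Matrix orthogonal polynomials with an arbitrary polynomial matrix potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the strong asymptotics of the $d\times d$ matrix polynomials orthogonal for $e^{-NQ/2}Be^{-NQ/2}$, for every confining Hermitian matrix polynomial $Q$. The size, the genus of the spectral curve and the number of cuts are arbitrary. The equilibrium measure need not be regular, and $B$ need not commute with $Q$. We deduce the limiting zero distributions, and we prove sine and Airy universality. We also show that, unlike the scalar theory, this theory does not extend to real-analytic potentials: for these the zeros may have no limiting distribution.

## 1. Introduction

Let $Q$ be a $d\times d$ matrix polynomial, Hermitian on $\mathbb R$, whose smallest eigenvalue tends to $+\infty$ as $x\to\pm\infty$. Let $B$ be continuous and positive definite on $\mathbb R$, with $|B(x)|\le Ce^{Cx^2}$. These are our only standing assumptions. For large $N$ put
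$$W_N=e^{-NQ/2}\,B\,e^{-NQ/2},$$
and let $P_n=P_{n,N}$ be the monic matrix polynomials with $\int_{\mathbb R} P_nW_NP_m^*\,dx=h_n\delta_{nm}$.

**Previous results.** For $d=1$, Deift, Kriecherbauer, McLaughlin, Venakides and Zhou [DKMVZ] obtained strong asymptotics and universality for all real-analytic potentials. For $d>1$ and a *scalar* potential $Q=vI$, strong asymptotics are due to Deaño and Román [DR] for one cut and to Lahiry [La] for regular equilibrium measures with several cuts. Both build on [DKR].

For non-scalar $Q$, the only result I know is that of Alves [Al]. He takes $d=2$, with $Q$ and $B$ real symmetric polynomials that commute with a fixed matrix polynomial of degree one, so that the spectral curve has genus zero. Assuming that the equilibrium measure is one-cut and regular, he finds the asymptotics away from the zeros, and the zero distributions of $\det P_N$ and of the entries.

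The passage from matrix orthogonality to a spectral curve appears in [DK, Ch, GK], for non-Hermitian weights from tiling models. In positive genus, [Be] treats a fixed weight on an elliptic curve and [BGK] develops the potential theory.

**New results.** We treat all $Q$ and $B$ as above.

- Theorem A gives strong asymptotics of $P_n$ and $h_n$. When $B$ does not commute with $Q$ a new effect appears: $B$ is replaced by its successive Schur complements, taken in the order of decreasing equilibrium density.
- Theorem B gives the zero distribution of $\det P_N$. For an irreducible spectral curve it also gives that of every entry.
- Theorem C gives universality in the bulk and at soft edges.
- Theorem D shows that "polynomial" cannot be replaced by "real-analytic".

Our errors are $o(1)$, and on the cuts the asymptotics of $P_n$ hold in $L^2$. In the cases where the Riemann–Hilbert method has been carried out, it gives sharper errors.

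**Method.** We use extremal properties, following Widom [Wi], and normal families, following Lubinsky [Lu]. Approximate polynomials are corrected by Hörmander's $\bar\partial$-estimate, as in [Ber, HW]. Non-analytic extensions are used as in [MM]. The main point is that trial polynomials are needed only for a dense set of amplitudes. These amplitudes may vanish to high order at all the troublesome points, so no local parametrix is required.

## 2. Results

Vectors are rows. For row functions on $\mathbb R$ we write $\langle f,h\rangle=\int fBh^*dx$ and $\|f\|^2=\langle f,f\rangle$. The letters $c,C$ denote positive constants independent of $N$.

### 2.1 The equilibrium problem

Let $X$ be the disjoint union of the compact Riemann surfaces of the distinct irreducible factors of $\det(\lambda-Q(z))$. It carries the meromorphic functions $z$ and $V=\lambda/2$, and the involution $\tau(z,\lambda)=(\bar z,\bar\lambda)$. The spectral projection $\Pi$ of $Q(z)$ for the eigenvalue $\lambda$ is a meromorphic matrix function on $X$. Put $X^\circ=z^{-1}(\mathbb C)$ and $X_{\mathbb R}=z^{-1}(\mathbb R)$.

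We apply Rellich's theorem [Ka, Thm. II.6.1] to $Q(z)$ and to $z^{\deg Q}Q(1/z)$. It shows that $X$ is unramified over $\mathbb R\cup\{\infty\}$, and that $\Pi$ is holomorphic and an orthogonal projection there. So over a thin strip $U\supset\mathbb R$ the surface consists of $r$ copies of $U$. A subscript $j$ denotes restriction to the $j$-th copy. Let $E_j(x)$ be the row space of $\Pi_j(x)$, and $d_j$ its dimension. The points over infinity are $\infty_1,\dots,\infty_r$. At each of them $V$ has a pole of even order, so $V_j(x)\ge cx^2$ for large $|x|$.

Define
$$G=\sup\{v:\ v\text{ subharmonic on }X^\circ,\ \ v\le\log^+|z|+O(1),\ \ v\le V\text{ on }X_{\mathbb R}\}.$$

**Proposition 1.** *(a) $G$ is continuous and subharmonic on $X^\circ$, and $G-\log|z|$ extends harmonically to each $\infty_a$. The measure $\mu=\Delta G/2\pi$ has compact support $S\subset X_{\mathbb R}$, which meets every component of $X$. On $X_{\mathbb R}$ we have $G\le V$, with equality on $S$.*

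*(b) We have $(dV-2\partial G)^2=q\,dz^2$, with $q$ meromorphic on $X$. Each $q_j$ is holomorphic in $U$ and not identically zero. On the $j$-th sheet, $\mu$ has the density $\rho_j=\pi^{-1}\sqrt{\max(-q_j,0)}$.*

Thus $S_j=\operatorname{supp}\rho_j$ is a finite, possibly empty, union of intervals, which we call cuts. Let $c_a$ be the value of $G-\log|z|$ at $\infty_a$, and put
$$\Gamma=\sum_a c_a\,\Pi(\infty_a).$$

### 2.2 The model problem

For real $x$, define the matrix $L(x)$ by Gram–Schmidt orthogonalization in the order of decreasing density. That is, for $u\in E_j(x)$, the row $uL(x)$ is the component of $u$ orthogonal to $\bigoplus_{\rho_i(x)>\rho_j(x)}E_i(x)$ for the inner product $uB(x)v^*$. The *effective weight* is $\hat B=LBL^*$. It satisfies
$$\Pi_i\hat B\,\Pi_j=0\quad\text{unless }\rho_i(x)=\rho_j(x).\tag{1}$$
The matrix $L$ is unipotent and locally bounded, so $\hat B$ and $\hat B^{-1}$ are locally bounded. If $B$ commutes with $Q$, then $L=I$ and $\hat B=B$.

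A *section* is a row function on an open subset of $X^\circ$ that is locally of the form $a\Pi$, with $a$ a holomorphic row. These are the holomorphic sections of a vector bundle. The *trace* of a section is $\operatorname{Tr}s(z)=\sum_{z(w)=z}s(w)$. We have
$$\operatorname{Tr}(p\Pi)=p\quad\text{for a row }p(z),\qquad(\operatorname{Tr}s)\Pi=s.$$
Let $Z$ be the finite union of the fibres of $z$ that contain a pole of $\Pi$. A trace can have poles only in $z(Z)$.

Let $\Omega=X\setminus S$. Giving each cut two sides produces a compact bordered surface $\overline\Omega$, with local coordinate $\sqrt{z-e}$ at an endpoint $e$. "Holomorphic on $\overline\Omega$" means holomorphic on a neighbourhood of $\overline\Omega$ in its double.

Let $\mathcal A_n$ be the space of sections on the finite part of $\overline\Omega$ that are $O(|z|^n)$ at infinity. The Hardy space $\mathcal H_n$ is its closure in $L^2(\partial\Omega,|dz|)$. For $s\in\mathcal H_n$, with boundary values $s_{j,\pm}$ from above and below, put
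$$f_\pm[s]=\sum_j 1_{S_j}\,s_{j,\pm}\,e^{-NV_j},\qquad \|s\|_*^2=\sum_\pm\int f_\pm[s]\,\hat B\,f_\pm[s]^*\,dx .$$

**Model problem.** For a row $u$, minimize $\|s\|_*$ over all $s\in\mathcal H_n$ whose trace has no poles off $\mathbb R$ and equals $uz^n+O(z^{n-1})$ at infinity.

The minimizer exists, is unique and is linear in $u$ (see §5). We write it as $uM_n$, and define $\mathsf h_n$ by $\|uM_n\|_*^2=u\,\mathsf h_nu^*$.

### 2.3 The theorems

**Theorem A (strong asymptotics).** *Fix $k\in\mathbb Z$, put $n=N+k$, and let $N\to\infty$.*

*(a) Uniformly on compact subsets of $\Omega\setminus Z$, which may contain the points $\infty_a$,*
$$e^{N\Gamma}\big(P_n(z)\Pi-M_n\big)=o\big(e^{NG}(1+|z|)^k\big).$$

*(b) The rows of $\;e^{N\Gamma}\big(P_ne^{-NQ/2}-(f_+[M_n]+f_-[M_n])L\big)$ tend to zero in the norm $\|\cdot\|$.*

*(c) We have $e^{N\Gamma}(h_n-\mathsf h_n)e^{N\Gamma}\to0$. The matrices $e^{N\Gamma}\mathsf h_ne^{N\Gamma}$ and their inverses are bounded.*

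One recovers $P_n$ from (a) by taking the trace.

**The explicit form.** Suppose that:

- $\det(\lambda-Q(z))$ is irreducible;
- $\Pi\,dz$ has no poles in $X^\circ$, as happens when the affine spectral curve is smooth;
- either $B$ commutes with $Q$, or the $q_j$ are distinct, as happens when the leading coefficient of $Q$ has distinct eigenvalues.

This covers generic $Q$ of any size and even degree, and also the weights of [Al].

Now $s\,dz$ is holomorphic for every section $s$, so traces have no poles. By (1), $\Pi_j\hat B=b_j\Pi_j$ a.e. on $S_j$, with $b_j$ scalar. The $b_j$ are the ratios of consecutive leading principal minors of $B$ in an orthonormal eigenbasis of $Q$, ordered by decreasing density.

Line bundles on open Riemann surfaces are trivial, so $\mathcal A_k$ has a generator $\mathbf e$. Put $u_a=\lim_{\infty_a}z^{-k}\mathbf e$. Let $g$ be a multivalued analytic function on $\Omega\cap X^\circ$ with real part $G$. Fix a branch near each $\infty_a$, and put $\hat c_a=\lim_{\infty_a}(g-\log z)$. Writing $s=e^{Ng}\psi\,\mathbf e$ turns Theorem A(a) into
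$$u_aP_n(z)\,\Pi=e^{N(g-\hat c_a)}\,\big(\psi_a+o(1)\big)\,\mathbf e,\qquad a=1,\dots,d.$$
Here $\psi_a$ minimizes $\oint_{\partial\Omega}|\psi|^2\,b\,|\mathbf e|^2|dz|$ among the scalar Hardy-class functions for which $e^{Ng}\psi$ is single-valued and $\psi(\infty_{a'})=\delta_{aa'}$. It depends on $N$ only through the unimodular multipliers of $e^{Ng}$.

This scalar problem is classical. By Fay's formula for the Szegő kernel [Fa, Ch. VI], $\psi_a$ is the linear combination, with the prescribed values at infinity, of the $d$ functions
$$\frac{\vartheta[\epsilon_0+N\epsilon_1]\big(\int_{\infty_{a'}^*}^{w}\big)}{D(w)\,E(w,\infty_{a'}^*)}.$$
Here $\vartheta$, $\int$ and $E$ are the theta function, Abel map and prime form of the double of $\overline\Omega$. The star denotes reflection in the double, and $\epsilon_0,\epsilon_1$ are real characteristics. The function $D$ is the outer half-order differential with $|D|^2=b|\mathbf e|^2|dz|$ on $\partial\Omega$. We do not use this formula in the proofs.

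**Theorem B (zeros).** *(a) The normalized zero counting measure of $\det P_N$ converges weakly to $d^{-1}\sum_jd_j\rho_j(x)\,dx$.*

*(b) Suppose that $\det(\lambda-Q(z))$ is irreducible. Let $u$ be a nonzero row and $v$ a nonzero column. Then the normalized zero counting measure of $uP_Nv$ converges weakly to the probability measure*
$$\frac1{2\pi}\Delta G_{\max},\qquad G_{\max}(z)=\max_{z(w)=z}G(w).$$

In particular, (b) applies to every entry of $P_N$. It contains the main theorem of [Al].

Next consider the weighted Christoffel–Darboux kernel
$$K_N(x,y)=B(x)^{1/2}e^{-NQ(x)/2}\sum_{m<N}P_m(x)^*h_m^{-1}P_m(y)\;e^{-NQ(y)/2}B(y)^{1/2}.$$

**Theorem C (universality).** *The following limits are locally uniform in $\xi,\eta\in\mathbb R$.*

*(a) Let $x_0\in\mathbb R$ be arbitrary. Let $\Theta(t)$ be the orthogonal projection onto $\big(\bigoplus_{\rho_j(x_0)>t}E_j(x_0)\big)B(x_0)^{1/2}$. Then*
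$$\frac1NK_N\Big(x_0+\frac\xi N,\,x_0+\frac\eta N\Big)\to\int_0^\infty\Theta(t)\cos\big(\pi t(\xi-\eta)\big)\,dt .$$

*(b) Let $x_0$ be the right endpoint of a cut of $S_j$, with $q_j'(x_0)\neq0$ and $x_0\notin S_i$ for $i\ne j$. Put $\sigma=(q_j'(x_0)N^2)^{1/3}$, and let $\Theta$ be the orthogonal projection onto $E_j(x_0)B(x_0)^{1/2}$. Then*
$$\frac1\sigma K_N\Big(x_0+\frac\xi\sigma,\,x_0+\frac\eta\sigma\Big)\to\Theta\int_0^\infty\operatorname{Ai}(\xi+t)\operatorname{Ai}(\eta+t)\,dt .$$

The projections $\Theta(t)$ are nested. So after a constant unitary conjugation the limit in (a) is diagonal, with the entry $\frac{\sin\pi\rho_j(x_0)(\xi-\eta)}{\pi(\xi-\eta)}$ repeated $d_j$ times. Locally, the determinantal process with kernel $K_N$ is therefore a superposition of independent sine processes.

**Theorem D (failure for analytic potentials).** *There is a real symmetric $2\times2$ matrix function $Q$, analytic in a strip around $\mathbb R$ and with eigenvalues $x^2$ and $2(x-1)^2+4$, such that for the weight $e^{-NQ}$ the normalized zero counting measures of $\det P_N$ do not converge.*

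## 3. The equilibrium problem

*Proof of Proposition 1.* The function $\log^+|z|-C$ is a competitor in the definition of $G$. For any competitor $v$, the function $\max_{z(w)=z}v(w)$ is subharmonic on $\mathbb C$ and has logarithmic growth. It is bounded on $[-1,1]$ by a constant independent of $v$. Comparison with the Green function of $\mathbb C\setminus[-1,1]$ therefore gives $G=\log^+|z|+O(1)$.

Comparison with solutions of the Dirichlet problem in half-discs shows that the upper regularization of $G$ is at most $V$ on $X_{\mathbb R}$. So $G$ is itself a competitor. By Poisson modification it is harmonic off the compact set $X_{\mathbb R}\cap\{G=V\}$. The singularities of $G-\log|z|$ at infinity are thus removable. By the minimum principle, $S$ meets every component of $X$.

Clearly $G\circ\tau=G$. So in $U$ we can write
$$G_j(z)=\int\log|z-x|\,d\mu_j(x)+\operatorname{Re}H_j(z),$$
with $H_j$ holomorphic and real on $\mathbb R$. Since $G_j=V_j$ on $S_j$, the potential of $\mu_j$ is continuous on its support. By the continuity principle it is continuous everywhere. This proves (a).

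For (b) we adapt the scalar result of [DKM]. Put $\tilde V=V_j-H_j$. The relations $G_j\le V_j$ on $\mathbb R$ and $G_j=V_j$ on $S_j$ are the Euler–Lagrange conditions for
$$\iint\log|x-y|^{-1}d\nu(x)\,d\nu(y)+2\int\tilde V\,d\nu .$$
So $\mu_j$ minimizes this energy among compactly supported measures on $\mathbb R$ of the same mass [ST, Ch. I].

Push $\mu_j$ forward by $x\mapsto x+\varepsilon h(x)$, where $h$ is the real or imaginary part of $1/(z-x)$ and $z\notin\mathbb R$. With $\mathcal C(z)=\int\frac{d\mu_j(x)}{z-x}$, the first variation gives $\mathcal C(z)^2=2\int\frac{\tilde V'(x)}{z-x}d\mu_j(x)$. Hence
$$q_j=(\tilde V'-\mathcal C)^2=\tilde V'(z)^2-2\int\frac{\tilde V'(z)-\tilde V'(x)}{z-x}\,d\mu_j(x),$$
which is holomorphic in $U$. In particular $\mathcal C$ is bounded, and Stieltjes inversion gives the density. The function $q$ is clearly meromorphic off $S$. Finally $q_j\not\equiv0$, because $V_j-G_j\to\infty$. ∎

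We record some consequences. First, $G$ is locally Lipschitz. Also,
$$V_j-G_j>0\ \text{ a.e. on }\mathbb R\setminus S_j,\qquad V_j-G_j\ge cx^2\ \text{ for large }|x|.\tag{2}$$

Let $\phi_j$ be the holomorphic function on $U\setminus\mathbb R$ with $\operatorname{Re}\phi_j=\operatorname{Re}V_j-G_j$ whose boundary values are real for large positive $x$. Then $(\phi_j')^2=q_j$. So $\phi_j'$ is continuous up to $\mathbb R$ from each side, and $\operatorname{Im}\phi'_{j,\pm}=\pm\pi\rho_j$. Therefore
$$\phi_{j,\pm}=\pm i\theta_j\ \text{ on }S_j,\qquad\theta_j(x)=-\pi\int_x^\infty\rho_j,\tag{3}$$
and, locally uniformly in $x$,
$$\operatorname{Re}\phi_j(x+iy)=(V_j-G_j)(x)-\pi\rho_j(x)|y|+o(|y|).\tag{4}$$

If $\rho_i=\rho_j>0$ at infinitely many points, then $q_i\equiv q_j$, and so $\theta_i\equiv\theta_j$. Hence there is a finite set $\mathcal E\subset\mathbb R$, containing all endpoints of cuts, such that on each component of $\mathbb R\setminus\mathcal E$:

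- each $\rho_j$ is either identically zero, or positive and analytic;
- the ordering of the $\rho_j$ is constant;
- $\rho_i=\rho_j>0$ implies $\theta_i\equiv\theta_j$.

## 4. Tools

Fix $k$, and put $n=N+k$ and $\mathcal H=\mathcal H_k$. Let $|\cdot|_2$ be the norm of $L^2(\partial\Omega,|dz|)$.

A collar neighbourhood of $\overline\Omega$ has no compact component. So it carries meromorphic functions with finitely many prescribed jets and no other poles. It also carries holomorphic 1-forms with prescribed periods [Fo, §§26, 28].

Let $g$ be a primitive of $2\partial G$ with $\operatorname{Re}g=G$. By Proposition 1(b), $e^g$ is a multivalued meromorphic function on $\overline\Omega$. It has unimodular multipliers $e^{i\alpha_l}$ along a homology basis. Let $\omega_l$ be holomorphic 1-forms dual to this basis. Choose $t_l\in[0,2\pi)$ with $t_l\equiv N\alpha_l \pmod{2\pi}$, and put
$$\Phi_N=\exp\Big(Ng-i\sum_lt_l\int\omega_l\Big).$$
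This function is single-valued, and $\mathcal H_n=\Phi_N\mathcal H$. Moreover,
$$|\Phi_N|\asymp e^{NG},\qquad\Phi_{N,j}=\kappa_{N,j}\,e^{N(V_j-\phi_j)}\ \text{ on }U\setminus\mathbb R,\qquad|\kappa_{N,j}|\asymp1.\tag{5}$$
On each half-strip, $\kappa_{N,j}$ is a unimodular constant times $\exp(-i\sum t_l\int\omega_l)$. So every subsequence has a further subsequence along which all the $\kappa_{N,j}$ converge uniformly.

**Lemma 2.** *(a) For $F\in\mathcal H$ we have $|F|\le C|F|_2(1+|z|)^k$ on compact subsets of $\Omega\setminus Z$. The jets of $F$ at the points of $Z$ are bounded functionals.*

*(b) On compact subsets of $U$ we have $|F_j(z)|\le C|F|_2\big(1+\operatorname{dist}(z,S_j)^{-1/2}\big)$.*

*(c) For every $m$, the elements of $\mathcal A_k$ that vanish to order $m$ at all boundary points over $\mathcal E$ are dense in $\mathcal H$.*

*Proof.* It suffices to consider $F\in\mathcal A_k$.

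(a) Choose a function $\beta$ holomorphic on $\overline\Omega$, with finitely many zeros, that vanishes at the endpoints of the cuts and vanishes to high order on $Z$ and at infinity. Then $|\beta F|^2$ is subharmonic. The harmonic measure $\varpi_w$ satisfies $|\beta|^2d\varpi_w\le C|dz|$, locally uniformly in $w\in\Omega$. So $|\beta F|\le C|F|_2$ on compact sets. Near the zeros of $\beta$, apply the maximum principle in a local frame.

(b) Apply Cauchy's formula in a rectangle in $U$ that contains $S_j$. By (a),
$$F_j(z)=\frac1{2\pi i}\int_{S_j}\frac{F_{j,+}-F_{j,-}}{x-z}\,dx+O(|F|_2).$$
Now use the Cauchy–Schwarz inequality.

(c) By [Ah] there is a holomorphic function $A$ on $\overline\Omega$, non-constant on each component, with $|A|=1$ on the boundary. For a boundary point $e$, consider $\frac{A(e)-A}{(1+\varepsilon)A(e)-A}$. It is holomorphic on $\overline\Omega$, is bounded by 1 and vanishes at $e$. It tends to 1 a.e. on the boundary as $\varepsilon\downarrow0$. Multiply $F$ by the $m$-th powers of these functions. ∎

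Let $\mathcal S_n$ be the finite-dimensional space of sections on all of $X^\circ$ that are $O(|z|^n)$. On $\mathbb R$ put
$$Rs=\sum_js_je^{-NV_j}.$$
Row polynomials $p$ of degree at most $n$ correspond, through $s=p\Pi$, to the elements of $\mathcal S_n$ whose trace has no poles. For these, $Rs=pe^{-NQ/2}$.

**Lemma 3.** *Fix a compact set $K\subset U$. Let $\tilde s=\tilde s\,\Pi$ be a row function on $X^\circ$ that is continuous over $U$, is a section outside $z^{-1}(K)$, and is $O(|z|^n)$. Suppose that $|\bar\partial\tilde s_j|\le\varepsilon e^{NG_j}$ in $U$ for all $j$. Then, for large $N$, there is $s\in\mathcal S_n$ such that $s-\tilde s$ has no poles in $X^\circ$ and*
$$\|R(s-\tilde s)\|+\sup_{\mathbb R}|R(s-\tilde s)|\le CN\varepsilon .$$

*Proof.* We use the Hörmander–Demailly theorem [De, Cor. 5.3] in the following form. Suppose that a line bundle $\mathcal L$ on $X$ has a continuous metric whose curvature current dominates a fixed area form. Then for every square-integrable $(0,1)$-form $\alpha$ with values in $\mathcal L\otimes K_X$ there is $v$ with $\bar\partial v=\alpha$ and $\|v\|_{L^2}\le C\|\alpha\|_{L^2}$. The constant does not depend on $\mathcal L$.

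Let $D=\sum\infty_a$, and let $\ell$ exceed the orders of the poles of $\Pi$. Take
$$\mathcal L=\mathcal O(ND)\otimes\mathcal L_0,\qquad\mathcal L_0=\mathcal O(kD-\ell Z)\otimes K_X^{-1},$$
and fix a smooth metric $m_0$ on $\mathcal L_0$.

The bundle $\mathcal O(D)$ has the metric $e^{-2G}$, whose curvature is nonnegative. It has positive degree on every component, so it also has a smooth metric $e^{-2G_0}$ of positive curvature. For a large fixed $N_0$, the metric $e^{-2(N-N_0)G-2N_0G_0}m_0$ satisfies the curvature hypothesis for all $N\ge N_0$. Since $G-G_0$ is bounded, this metric is uniformly comparable to $e^{-2NG}m_0$.

Solving componentwise, we obtain a row $v$ with values in $\mathcal O(nD-\ell Z)$ such that $\bar\partial v=\bar\partial\tilde s$ and $\|v\|_{L^2}\le C\varepsilon$.

The local weights of the metric change by a bounded factor on coordinate discs of radius $t=1/N$. On such a disc $\mathbb D$, the Cauchy–Pompeiu formula gives
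$$|v(0)|\le C\big(t^{-1}\|v\|_{L^2(\mathbb D)}+t\sup_{\mathbb D}|\bar\partial v|\big).$$
Hence $|v_j|\le CN\varepsilon(1+|x|)^ke^{NG_j}$ on $\mathbb R$.

Put $s=\tilde s-v\Pi$. The row $v\Pi$ has no poles in $X^\circ$, and $\bar\partial(v\Pi)=\bar\partial\tilde s$. So $s\in\mathcal S_n$. The estimate follows from (2) and the growth bound on $B$. ∎

**Lemma 4.** *Let $\Lambda_N:H_N\to\mathbb C^m$ and $\Lambda:H\to\mathbb C^m$ be bounded linear maps on Hilbert spaces. Assume:*

*(i) Every bounded sequence $f_N\in H_N$, defined along any subsequence, has a further subsequence along which $\Lambda_Nf_N\to\Lambda f$ for some $f\in H$ with $\|f\|\le\liminf\|f_N\|$.*

*(ii) For each $f$ in a dense subspace of $H$ there are $f_N\in H_N$ with $\Lambda_Nf_N\to\Lambda f$ and $\|f_N\|\to\|f\|$.*

*Then $\Lambda_N\Lambda_N^*\to\Lambda\Lambda^*$.*

*Proof.* We have $\|\Lambda_N^*v\|=\sup_{\|f\|\le1}|(\Lambda_Nf,v)|$. By (i), the upper limit of this quantity is at most $\|\Lambda^*v\|$. By (ii), its lower limit is at least $\|\Lambda^*v\|$. Now polarize. ∎

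## 5. Proof of Theorem A

It suffices to show that every subsequence has a further subsequence along which the theorem holds. So we may assume that the $\kappa_{N,j}$ converge uniformly. By (3) and (5), for $F\in\mathcal H$,
$$f_\pm[\Phi_NF]=\sum_j1_{S_j}(\kappa_NF)_{j,\pm}\,e^{\mp iN\theta_j}.$$

Let $(F,H)_N$ be the model inner product of $\Phi_NF$ and $\Phi_NH$. By (1) and the last property of $\mathcal E$, the phases cancel:
$$(F,H)_N=\sum_\pm\sum_{i,j}\int_{S_i\cap S_j}(\kappa_NF)_{i,\pm}\,\hat B\,(\kappa_NH)_{j,\pm}^*\,dx .$$
So $(\cdot,\cdot)_N$ converges, uniformly on bounded sets, to an inner product $(\cdot,\cdot)$ whose norm is equivalent to $|\cdot|_2$. Define uniformly bounded operators from $\mathcal H$ to $L^2(B\,dx)$ by
$$T_NF=\big(f_+[\Phi_NF]+f_-[\Phi_NF]\big)L .$$

**Proposition 5.** *Let $F,H\in\mathcal H$.*

*(a) $\langle T_NF,T_NH\rangle\to(F,H)$.*

*(b) Let $s_N\in\mathcal S_n$, with $\|Rs_N\|$ bounded. Then $F_N=s_N/\Phi_N$ is bounded in $\mathcal H$, and $\langle Rs_N,T_NH\rangle-(F_N,H)\to0$.*

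*(c) There are $s_N\in\mathcal S_n$ with $\|Rs_N-T_NF\|\to0$.*

*Proof of (a).* The quantity equals $(F,H)_N$ plus the terms that pair $f_+$ with $f_-$. By (1), these terms carry a factor $e^{\pm2iN\theta_j}$. Since $\theta_j'>0$ a.e. on $S_j$, they tend to zero by the Riemann–Lebesgue lemma.

*Proof of (b).* Put $f_i=s_{N,i}e^{-NV_i}=(Rs_N)\Pi_i$. These functions are bounded in $L^2_{\rm loc}$, and $|F_{N,i,\pm}|\asymp|f_i|$ on $S_i$. So $F_N$ is bounded.

The product $\langle Rs_N,T_NH\rangle$ is a sum of terms
$$\int_If_i\,e^{\pm iN\theta_j}\,BL^*(\kappa_NH)_{j,\pm}^*\,dx,$$
where $I$ is a component of $S_j\setminus\mathcal E$. There are three cases.

*Case $\rho_i>\rho_j$ on $I$.* The integrand vanishes, by the definition of $L$.

*Case $\rho_i=\rho_j$ on $I$.* The row $f_iL-f_i$ lies in the sum of the eigenspaces of larger density, so it is $B$-orthogonal to $E_jL$. We may therefore replace $BL^*$ by $\hat B$. Also $f_ie^{\pm iN\theta_j}=(\kappa_NF_N)_{i,\pm}$. These terms add up to $(F_N,H)_N$.

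*Case $\rho_i<\rho_j$ on $I$.* The factor $BL^*(\kappa_NH)^*_{j,\pm}$ converges in $L^2(I)$. So it suffices to show that $f_ie^{\pm iN\theta_j}\to0$ weakly in $L^2(I)$. For this it is enough to show that its integral over each compact interval $I'\subset I$ tends to zero.

This function is the boundary value, from the side $\pm$, of $\kappa_{N,i}F_{N,i}\,e^{N(\phi_j-\phi_i)}$. By (4) and Lemma 2(b), the latter is $O(|y|^{-1/2}e^{-cN|y|})$ at $x+iy$, for $x\in I'$ and small $|y|$. Replace $I'$ by the other three sides of a thin fixed rectangle. The integral over these sides tends to zero.

*Proof of (c).* Write $f_\pm=f_\pm[\Phi_NF]$. We approximate the two parts of
$$T_NF=(f_++f_-)+(f_++f_-)(L-I)$$
separately.

*The first part.* By Lemma 2(c), we may assume that $F\in\mathcal A_k$ and that $F$ vanishes to a high order $m$ at the boundary points over $\mathcal E$. Put $s=\Phi_NF$.

For a component $I=(a,b)$ of $S_j\setminus\mathcal E$, let $\delta(x)=(x-a)(b-x)$. Consider the lens $\{x+iy:\ x\in I,\ |y|<\varepsilon_0\delta(x)\}$ on sheet $j$. For a small fixed $\varepsilon_0$, the boundary values $s_{j,\pm}$ continue analytically to the whole lens. Call the continuations $s^\pm$.

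Near $a$ we have $q_j=-c(z-a)^l(1+O(z-a))$ for some $l\ge0$, and similarly near $b$. So, after decreasing $\varepsilon_0$, there is $\nu$ such that $\operatorname{sign}(y)\operatorname{Im}\phi_j'\ge c\,\delta(x)^\nu$ in the lens. Integrating in $y$ gives
$$\operatorname{Re}\phi_j(x+iy)\le-c\,\delta(x)^\nu|y|.$$
The exponent $\nu$ depends only on $q$.

Let $\chi=\chi_0\big(y/(\varepsilon_0\delta(x))\big)$, where $\chi_0\in C_c^\infty(-1,1)$ equals 1 near 0. Define
$$\tilde s=s+\chi s^\mp\ \text{ in the half }\pm y>0\text{ of each lens},\qquad\tilde s=s\ \text{ elsewhere}.$$
Near $I$ we have $\tilde s=s^++s^-$, so the jump has disappeared. At $a$ and $b$ the function $\tilde s$ is continuous, so these points contribute nothing to $\bar\partial\tilde s$.

By (3), the continuation of $\phi_j$ across $I$ is $-\phi_j$. Therefore
$$|s^\mp|\,e^{-NG_j}\le C\delta^{m/2}e^{2N\operatorname{Re}\phi_j}\qquad\text{for }\pm y>0 .$$
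On the support of $\bar\partial\chi$ we have $|y|\ge c\delta$ and $|\bar\partial\chi|\le C/\delta$. So, for $m\ge4\nu+6$,
$$|\bar\partial\tilde s_j|\,e^{-NG_j}\le C\delta^{m/2-1}e^{-cN\delta^{\nu+1}}\le CN^{-2}.$$
By Lemma 3, $R\tilde s$ is within $O(1/N)$ of $R\mathcal S_n$. Finally,
$$R\tilde s-(f_++f_-)=\sum_j1_{\mathbb R\setminus S_j}\,s_je^{-NV_j}.$$
The $j$-th term is $O\big((1+|x|)^ke^{-N(V_j-G_j)}\big)$. It tends to zero in norm, by (2) and dominated convergence.

*The second part.* This is a finite sum of terms $a_N\Pi_i\,e^{\mp iN\theta_j}$. Each term lives on a component $I$ of $\mathbb R\setminus\mathcal E$ on which $\rho_i>\rho_j>0$, and $a_N$ converges in $L^2(I)$. So we may replace $a_N$ by a fixed row $a\in C_c^\infty(I)$. Put
$$\tilde a(x+iy)=\chi_0(y/\varepsilon_0)\big(a(x)+iya'(x)-\tfrac12y^2a''(x)\big),$$
so that $|\bar\partial\tilde a|\le Cy^2$. For small $\varepsilon_0$, the function $\theta_j$ continues analytically to the support of $\tilde a$.

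Let $\tilde s_i=\tilde a\,\Pi_i\,e^{N(V_i\mp i\theta_j)}$ on sheet $i$, and $\tilde s=0$ elsewhere. We have $|\operatorname{Im}\theta_j(x+iy)|=\pi\rho_j(x)|y|+o(|y|)$ and $\rho_i>\rho_j$. So (4) gives, for small $\varepsilon_0$,
$$|\bar\partial\tilde s_i|\,e^{-NG_i}\le Cy^2e^{-cN|y|}\le CN^{-2}.$$
Lemma 3 applies again. ∎

**End of the proof of Theorem A.** Give $\mathcal S_n$ the norm $\|Rs\|$, and give $\mathcal H$ the inner product $(\cdot,\cdot)$. For a bounded map $\Lambda:\mathcal H\to\mathbb C^m$, put $\Lambda_Ns=\Lambda(s/\Phi_N)$. We check the hypotheses of Lemma 4.

For (i), let $F$ be a weak limit of $s_N/\Phi_N$. By parts (a) and (b) of Proposition 5,
$$(F,F)=\lim\langle Rs_N,T_NF\rangle\le(F,F)^{1/2}\liminf\|Rs_N\|.$$
For (ii), take $s_N$ from part (c). By (a) and (b), $\|Rs_N\|^2\to(F,F)$ and $s_N/\Phi_N\to F$ weakly. Hence
$$\Lambda_N\Lambda_N^*\to\Lambda\Lambda^*\qquad\text{for every }\Lambda.\tag{6}$$

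Next we express the constraints. Choose $\ell$ so large that a section whose $\ell$-jets vanish on $Z$ has no poles there as a row function. Put
$$\Lambda_0F=\Big(\ell\text{-jets of }F\text{ on }Z,\ \ \lim_{z\to\infty}z^{-k}\operatorname{Tr}F\Big).$$
This map is bounded by Lemma 2. It is surjective, since we can take $F=a\Pi$ and prescribe the jets of $a$.

The trace of $\Phi_NF$ has no poles and has leading coefficient $ue^{N\Gamma}$ exactly when
$$\Lambda_0F\in A_N:=J_N\times\{uY_N\}.$$
Here $J_N$ is a linear subspace of the space of jets, and
$$Y_N=\sum_a\Pi(\infty_a)\lim_{\infty_a}\frac{e^{Nc_a}z^N}{\Phi_N}.$$
In particular, the model problem is uniquely solvable. By (5), $Y_N$ and $Y_N^{-1}$ are bounded. Passing to a subsequence, we may assume that $J_N\to J$ in a Grassmannian and that $Y_N\to Y$ with $Y$ invertible.

Consider the following three minimizers.

- $F_N=ue^{N\Gamma}P_n\Pi/\Phi_N$. By orthogonality, $\Phi_NF_N$ has the least norm in $\mathcal S_n$ under the constraint $A_N$.
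- $\tilde F_N=ue^{N\Gamma}M_n/\Phi_N$. It has the least norm in $(\mathcal H,(\cdot,\cdot)_N)$ under the same constraint.
- $F$, the element of least norm in $(\mathcal H,(\cdot,\cdot))$ with $\Lambda_0F\in J\times\{uY\}$.

In any Hilbert space, the element of least norm with $\Lambda_0f\in A$ is $\Lambda_0^*(\Lambda_0\Lambda_0^*)^{-1}a$, where $a$ minimizes $((\Lambda_0\Lambda_0^*)^{-1}a,a)$ on $A$. So its norm, and its value under any further functional $\Lambda_1$, depend continuously on $A$ and on the Gram matrix of $(\Lambda_0,\Lambda_1)$.

By (6), therefore, $F_N\to F$ weakly and $\|R(\Phi_NF_N)\|^2\to(F,F)$. In the same way $\tilde F_N\to F$ weakly and $(\tilde F_N,\tilde F_N)_N\to(F,F)$. Hence $\tilde F_N\to F$ strongly.

By Lemma 2(a), weak convergence implies locally uniform convergence, which gives (a). The convergence of the norms gives (c), since $F\ne0$ when $u\ne0$. Finally, by Proposition 5,
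$$\|R(\Phi_NF_N)-T_NF\|^2\to(F,F)-2(F,F)+(F,F)=0 .$$
Since $\|T_N(F-\tilde F_N)\|\to0$, this gives (b). ∎

## 6. Proof of Theorem B

**(a)** For large $|z|$, let $\Pi^a(z)$ be the branch of $\Pi$ near $\infty_a$. Let $g^a=\log z+c_a+o(1)$ be the analytic function there with real part $G$. Put
$$\tilde P_n=z^{-k}e^{N\Gamma}P_n\sum_ae^{-Ng^a}\Pi^a .$$
By §5, these matrices are holomorphic and uniformly bounded in a fixed neighbourhood of $\infty$, and $\tilde P_n(\infty)=I$. So $\tilde P_N=I+O(1/z)$ uniformly in $N$. Hence the zeros of $\det P_N$ are uniformly bounded, and for large $|z|$
$$\frac1N\log|\det P_N|\to\sum_{z(w)=z}\operatorname{rank}\Pi(w)\,G(w)-\operatorname{tr}\Gamma .$$

The right side extends to a subharmonic function on $\mathbb C$ with Riesz measure $\sum d_j\rho_j\,dx$, and it is $d\log|z|+o(1)$ at infinity. So it equals $\int\log|z-x|\sum d_j\rho_j(x)\,dx$. The zeros of $\det P_N$ are real [DPS], and a compactly supported measure on $\mathbb R$ is determined by its potential near infinity. This proves (a).

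*Remark.* The coefficients of the recurrence $zP_n=P_{n+1}+\beta_nP_n+\gamma_nP_{n-1}$ satisfy $\gamma_n=h_nh_{n-1}^{-1}$ and $e^{N\Gamma}\beta_ne^{-N\Gamma}=\lim_{z\to\infty}z(\tilde P_n-\tilde P_{n+1})$. So Theorem A also determines $e^{N\Gamma}\beta_ne^{-N\Gamma}$ and $e^{N\Gamma}\gamma_ne^{-N\Gamma}$ up to $o(1)$.

**(b)** Now $X$ is connected and $\Pi$ has rank one. Let $X_+$ be the part of $X$ over the upper half-plane. If $X'$ is a component of $X_+$, then $\overline{X'}\cup\tau\overline{X'}$ is open and closed in $X$. So $X_+$ is connected, and hence so is $\Omega$.

*Step 1: for almost every $z$, the values of $G$ over $z$ are distinct.* Suppose not. By symmetry and harmonicity, two different branches of $G$ coincide over a disc in the upper half-plane. Since $X_+$ is connected, we can continue them within the upper half-plane to sheets $j\ne i$ over $U$, with $S_j\neq\emptyset$. Then $G_i=G_j$ in $U$, by symmetry and continuity. So $S_i=S_j$, and $V_i=V_j$ on $S_j$. This forces $V_i\equiv V_j$, which is false.

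*Step 2: the amplitudes do not vanish.* Let $c(u)=\min\{c_a:u\Pi(\infty_a)\ne0\}$. Then $e^{Nc(u)}u=u_Ne^{N\Gamma}$, where $u_N$ has a nonzero limit. By §5 with $k=0$, along a subsequence of any given subsequence,
$$F_N=e^{Nc(u)}uP_N\Pi/\Phi_N\to F\not\equiv0$$
locally uniformly in $\Omega\setminus Z$. Suppose that $Fv\equiv0$. Since $\Pi$ has rank one and $\Omega$ is connected, this gives $\Pi v\equiv0$. Then $v=\operatorname{Tr}(\Pi v)=0$, a contradiction. So the zeros of $Fv$ are isolated.

*Step 3: conclusion.* We have $e^{Nc(u)}uP_Nv=\operatorname{Tr}(\Phi_NF_Nv)$. By Steps 1 and 2, for almost every $z$ one term of the trace dominates. Thus
$$\tfrac1N\log|uP_Nv|\to G_{\max}-c(u)\quad\text{a.e.}$$
These subharmonic functions are uniformly bounded above on each large circle, and hence on compact sets. By [Hö, Thm. 3.2.12] they converge in $L^1_{\rm loc}$. So their Riesz measures converge vaguely to $\Delta G_{\max}/2\pi$.

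The limit has mass 1, since $G_{\max}=\log|z|+O(1)$ at infinity. The approximating measures have mass $\deg(uP_Nv)/N\le1$. So these masses tend to 1, and the convergence is weak. ∎

## 7. Proof of Theorem C

Take $k=-1$, and put $\sigma=N$ in case (a). Let $H_N$ be the space of row polynomials of degree less than $N$, with the norm $\|pe^{-NQ/2}\|$. For $p\in H_N$ put
$$a_{N,j}(\zeta)=\sigma^{-1/2}\big(p\,\Pi_je^{-NV_j}\big)(x_0+\zeta/\sigma),\qquad a_N=\sum_ja_{N,j}.$$
Given real sequences $\xi_N\to\xi$ and $\eta_N\to\eta$, we apply Lemma 4 to $\Lambda_Np=(a_N(\xi_N),a_N(\eta_N))$. Up to the continuous factors $B^{1/2}$, the blocks of $\Lambda_N\Lambda_N^*$ are the values of the rescaled kernel.

By (5) and Lemma 2(b), if $p$ has norm at most 1, then locally uniformly in $\zeta$,
$$|a_{N,j}(\zeta)|\le C\,|\operatorname{Im}\zeta|^{-1/2}\,e^{-N\operatorname{Re}\phi_j(x_0+\zeta/\sigma)}.\tag{7}$$

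**(a)** Write $\rho_j=\rho_j(x_0)$. Let $H$ consist of the sums $a=\sum a_j$, where $a_j\in L^2(\mathbb R)$ takes values in $E_j(x_0)$ and has Fourier transform supported in $[-\pi\rho_j,\pi\rho_j]$. Give it the squared norm $\int aB(x_0)a^*$. By Plancherel's theorem, the reproducing kernel of the space $\{aB(x_0)^{1/2}:a\in H\}$ is the claimed limit. It remains to verify (i) and (ii).

(i) By (4) and (7),
$$|a_{N,j}(\zeta)|\le C|\operatorname{Im}\zeta|^{-1/2}e^{\pi\rho_j|\operatorname{Im}\zeta|+o(1)}.$$
This bound is locally integrable, so the $a_{N,j}$ form a normal family. By the sub-mean value inequality, any limit $a_j$ is entire of exponential type at most $\pi\rho_j$. Fatou's lemma gives the norm inequality, and the Paley–Wiener theorem gives $a\in H$.

(ii) Let each $a_j$ have Fourier transform in $C_c^\infty(-\pi\rho_j,\pi\rho_j)$, with $a_j=0$ if $\rho_j=0$. Then, for some $c>0$ and all $m$,
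$$|a_j(\zeta)|\le C_m(1+|\zeta|)^{-m}e^{(\pi\rho_j-c)|\operatorname{Im}\zeta|}.$$
Let $\chi$ be a cutoff with small support that equals 1 near $x_0$. Put
$$\tilde s_j=N^{1/2}\chi(z)\,a_j(N(z-x_0))\,\Pi_j\,e^{NV_j}.$$
By (4), $|\bar\partial\tilde s_j|e^{-NG_j}=O(N^{-m})$ for every $m$. Lemma 3 gives a section $s$ without poles, so $p=\operatorname{Tr}s$ lies in $H_N$. For this $p$ we have $a_N\to a$ locally uniformly on $\mathbb R$, and the norms converge.

**(b)** Put $\varphi(\zeta)=\frac23\operatorname{Re}\zeta^{3/2}$, with the principal branch. The function $q_j$ has a simple zero at $x_0$, and $V_j\ge G_j$ on $\mathbb R$. So there is a conformal map $\omega$ near $x_0$, real on $\mathbb R$, with
$$\omega(x_0)=0,\qquad\omega'(x_0)=q_j'(x_0)^{1/3},\qquad N\operatorname{Re}\phi_j=\varphi(N^{2/3}\omega).$$

For a solution $y$ of Airy's equation, write $y[b](\zeta)=\int b(t)y(\zeta+t)\,dt$. The Airy transform $b\mapsto\operatorname{Ai}[b]$ is unitary on $L^2(\mathbb R)$. Let $H$ be the image under it of $L^2((0,\infty);E_j(x_0))$, with squared norm $\int aB(x_0)a^*$. As in (a), this space gives the claimed limit kernel.

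We need two estimates. We have $\operatorname{Ai}=A_++A_-$, where $A_\pm(\zeta)=-e^{\mp2\pi i/3}\operatorname{Ai}(e^{\mp2\pi i/3}\zeta)$. The standard asymptotics give $|\operatorname{Ai}|\le Ce^{-\varphi}$ on $\mathbb C$, and $|A_\pm|\le Ce^{\varphi}$ for $\pm\operatorname{Im}\zeta\ge0$. Moreover, $\varphi(\zeta+t)$ is nondecreasing in $t$, and $\zeta\,y[b]=y[b''-tb]$ for $b\in C_c^\infty$. So, for every $m$,
$$|\operatorname{Ai}[b]|\le C_m(1+|\zeta|)^{-m}e^{-\varphi}\ \text{ on }\mathbb C,\qquad b\in C_c^\infty(0,\infty),\tag{8}$$
$$|A_\pm[b]|\le C_m(1+|\zeta|)^{-m}e^{\varphi}\ \text{ for }\pm\operatorname{Im}\zeta\ge0,\qquad b\in C_c^\infty(-\infty,0).\tag{9}$$

(i) For $i\ne j$, Lemma 2(b) gives $a_{N,i}=O(\sigma^{-1/2})$ on compact subsets of $\mathbb R$. By (7), the $a_{N,j}$ form a normal family. Any limit $a$ is entire, obeys the norm inequality by Fatou's lemma, and satisfies $|a|\le C|\operatorname{Im}\zeta|^{-1/2}e^{-\varphi}$. Averaging over discs of radius $(1+|\zeta|)^{-1/2}$ gives $|a|\le C(1+|\zeta|)^{1/4}e^{-\varphi}$.

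By (9) and Cauchy's theorem in the two half-planes, $\int_{\mathbb R}a\,A_\pm[b]=0$ for all $b\in C_c^\infty(-\infty,0)$. So $a$ is orthogonal to the Airy transform of $L^2(-\infty,0)$, which means that $a\in H$.

(ii) For $a=\operatorname{Ai}[b]$ with $b\in C_c^\infty((0,\infty);E_j(x_0))$, put
$$\tilde s_j=\sigma^{1/2}\chi(z)\,a(N^{2/3}\omega(z))\,\Pi_j\,e^{NV_j},$$
and $\tilde s=0$ on the other sheets. By (8), $|\bar\partial\tilde s_j|e^{-NG_j}=O(N^{-m})$ for every $m$. Conclude with Lemma 3, as in (a). ∎

## 8. Proof of Theorem D

Put $N_k=2^{4^k}$, $\lambda_1=x^2$ and $\lambda_2=2(x-1)^2+4=\lambda_1+(x-2)^2+2$. Define
$$\gamma(x)=\sum_{k\ge1}e^{-N_k}\cos(6N_kx),\qquad\Pi=\frac1{1+\gamma^2}\begin{pmatrix}1&\gamma\\\gamma&\gamma^2\end{pmatrix},\qquad Q=\lambda_1\Pi+\lambda_2(I-\Pi).$$
For $|\operatorname{Im}z|<1/12$, the function $\gamma$ is analytic and $|\gamma|<1$. So $Q$ is analytic in this strip. We show that the mean of the zeros of $\det P_N$ tends to $0$ along $N=N_k$, and to $1/2$ along $N=N_{k-1}^2$.

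**Reduction to a scalar form.** Let $\mathcal P$ be the space of scalar polynomials of degree less than $N$. For $|t|\le1$, let $D_N(t)$ be the Gram determinant of the weight $e^{-N(Q+txI)}$ on $\mathcal P^2$, in the monomial basis. Put $\|p\|_i^2=\int|p|^2e^{-N(\lambda_i+tx)}dx$.

Since $|\gamma|\le1$ and $\lambda_2\ge\lambda_1$, the squared norm of $(p_1,p_2)$ is comparable, with absolute constants, to $\|p_1+\gamma p_2\|_1^2+\|p_2\|_2^2$. Taking a Schur complement gives
$$\log D_N(t)=\log\det\|\cdot\|_1^2+\log\det\mathfrak q+O(N),\qquad\mathfrak q(p)=\operatorname{dist}_1(\gamma p,\mathcal P)^2+\|p\|_2^2 .$$
Both determinants are Gram determinants on $\mathcal P$.

**Hermite estimates.** For $p\in\mathcal P$, the function $f=pe^{-N(x^2+tx)/2}$ is a combination of the first $N$ Hermite functions of $y=\sqrt N(x+t/2)$. On their span, $-\partial_y^2+y^2\le2N$. Hence
$$\|f'\|_{L^2}\le\sqrt2\,N\|f\|_{L^2},\qquad\|xp\|_1\le2\|p\|_1 .$$
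The second bound and Jensen's inequality give the lower bound in
$$e^{-18N}\|p\|_1^2\le\|p\|_2^2\le e^{-2N}\|p\|_1^2.\tag{10}$$

For two such functions $f,h$ of norm 1, integration by parts gives $|\int e^{i\omega x}f\bar h|\le2\sqrt2N/|\omega|$. So $\|f\cos6Nx\|_{L^2}^2\ge\frac12-\frac{\sqrt2}{12}$, while the projection of $f\cos6Nx$ onto the span has squared norm at most $\frac29$. Therefore
$$\tfrac13\|p\|_1\le\operatorname{dist}_1(p\cos6Nx,\mathcal P)\le\|p\|_1.\tag{11}$$

**The two subsequences.** Let $N=N_k$ or $N=N_{k-1}^2$. Put $\ell=\lceil N/\sqrt{\log N}\,\rceil$, and let $\deg p<N-\ell$.

The sum $\gamma_{<k}$ of the first $k-1$ terms of $\gamma$ has frequencies at most $6\sqrt N$. Replacing it by its Taylor polynomial of degree $\ell-1$ gives
$$\operatorname{dist}_1(\gamma_{<k}\,p,\mathcal P)\le\frac{(12\sqrt N)^\ell}{\ell!}\|p\|_1\le e^{-cN\sqrt{\log N}}\|p\|_1 .$$
The rest of the series is $e^{-N}\cos6Nx+O(e^{-N^2})$ if $N=N_k$, and $O(e^{-N^2})$ if $N=N_{k-1}^2$. By (10) and (11), on a subspace of codimension $\ell$,
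$$\mathfrak q\asymp e^{-2N}\|\cdot\|_1^2\quad(N=N_k),\qquad\mathfrak q\asymp\|\cdot\|_2^2\quad(N=N_{k-1}^2).$$
On all of $\mathcal P$ these forms are comparable within a factor $e^{CN}$. By the min-max principle, replacing $\mathfrak q$ by its comparison form changes $\log\det\mathfrak q$ by $O(N\ell)=o(N^2)$.

Completing the square shows that the Gram determinant of $e^{-N(\alpha(x-\beta)^2+tx)}$ on $\mathcal P$ equals its value at $t=0$ times $e^{N^2(t^2/(4\alpha)-\beta t)}$. Hence
$$\frac1{N^2}\log\frac{D_N(t)}{D_N(0)}\to\begin{cases}t^2/2,&N=N_k,\\3t^2/8-t,&N=N_{k-1}^2.\end{cases}$$
By Andréief's identity, $D_N(t)$ is the Laplace transform of a positive measure. So the left side is convex in $t$, and its derivative at $0$ converges as well.

The $2N$ zeros of $\det P_N$ are the eigenvalues of the compression $\mathcal J_N$ of multiplication by $x$ to $\mathcal P^2$ [DPS]. Also $(\log D_N)'(0)=-N\operatorname{tr}\mathcal J_N$. So the mean of the zeros tends to $0$ along the first subsequence and to $1/2$ along the second.

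**The zeros are bounded.** Take $t=0$. The bound $\|xp\|_1\le2\|p\|_1$ then holds for $\deg p<2N$. We also have $e^{-N\lambda_2}I\le e^{-NQ}\le e^{-N\lambda_1}I$. Together with (10), this gives, for $p\in\mathcal P^2$,
$$\int_{|x|>T}x^2\,pe^{-NQ}p^*\,dx\le T^{2-2N}\,4^Ne^{18N}\int pe^{-NQ}p^*\,dx .$$
With $T=2e^9$ we get $\|\mathcal J_N\|\le\sqrt2\,T$.

So all the zero counting measures live on one compact interval. Their means do not converge, and hence neither do the measures. ∎

## References

[Ah] L. Ahlfors, Open Riemann surfaces and extremal problems on compact subregions, *Comment. Math. Helv.* 24 (1950).

[Al] V. Alves, Asymptotics of matrix orthogonal polynomials with non-scalar varying exponential weights, arXiv:2611.12262.

[Be] M. Bertola, Nonlinear steepest descent approach to orthogonality on elliptic curves, arXiv:2108.11576.

[Ber] R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, *Amer. J. Math.* 131 (2009).

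[BGK] M. Bertola, A. Groot, A. Kuijlaars, Critical measures on higher genus Riemann surfaces, arXiv:2207.02068.

[Ch] C. Charlier, Matrix orthogonality in the plane versus scalar orthogonality in a Riemann surface, *Trans. Math. Appl.* 5 (2021).

[De] J.-P. Demailly, *Analytic Methods in Algebraic Geometry*, International Press, 2012.

[DK] M. Duits, A. Kuijlaars, The two-periodic Aztec diamond and matrix valued orthogonal polynomials, *J. Eur. Math. Soc.* 23 (2021).

[DKM] P. Deift, T. Kriecherbauer, K. McLaughlin, New results on the equilibrium measure for logarithmic potentials in the presence of an external field, *J. Approx. Theory* 95 (1998).

[DKMVZ] P. Deift, T. Kriecherbauer, K. McLaughlin, S. Venakides, X. Zhou, Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory, *Comm. Pure Appl. Math.* 52 (1999).

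[DKR] A. Deaño, A. Kuijlaars, P. Román, Asymptotics of matrix valued orthogonal polynomials on $[-1,1]$, *Adv. Math.* 423 (2023).

[DPS] D. Damanik, A. Pushnitski, B. Simon, The analytic theory of matrix orthogonal polynomials, *Surv. Approx. Theory* 4 (2008).

[DR] A. Deaño, P. Román, Asymptotics of matrix orthogonal polynomials on the real line, arXiv:2508.04908.

[Fa] J. Fay, *Theta Functions on Riemann Surfaces*, Lecture Notes in Math. 352, Springer, 1973.

[Fo] O. Forster, *Lectures on Riemann Surfaces*, Springer, 1981.

[GK] A. Groot, A. Kuijlaars, Matrix-valued orthogonal polynomials related to hexagon tilings, *J. Approx. Theory* 270 (2021).

[Hö] L. Hörmander, *Notions of Convexity*, Birkhäuser, 1994.

[HW] H. Hedenmalm, A. Wennman, Riemann–Hilbert hierarchies for hard edge planar orthogonal polynomials, arXiv:2008.02682.

[Ka] T. Kato, *Perturbation Theory for Linear Operators*, Springer, 1966.

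[La] S. Lahiry, Matrix Szegő function and matrix orthogonal polynomials for multiple cuts, arXiv:2608.11043.

[Lu] D. Lubinsky, Universality limits in the bulk for arbitrary measures on compact sets, *J. Anal. Math.* 106 (2008).

[MM] K. McLaughlin, P. Miller, The $\bar\partial$ steepest descent method for orthogonal polynomials on the real line with varying weights, arXiv:0805.1980.

[ST] E. Saff, V. Totik, *Logarithmic Potentials with External Fields*, Springer, 1997.

[Wi] H. Widom, Extremal polynomials associated with a system of curves in the complex plane, *Adv. Math.* 3 (1969).
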